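\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage[english]{babel}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\PP}{{\bf P}}
\newcommand{\ZZ}{{\bf Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\II}{\mathcal{I}}

\begin{document}
\title[Isotropy of quadratic spaces]{\'Etale multisections over regular local rings and isotropy of quadratic spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $R$ be a regular local ring in which $2$ is invertible and let $K$ be its field of fractions. A conjecture of Colliot-Th\'el\`ene predicts that a quadratic space over $R$ is isotropic as soon as it is isotropic over $K$. The known approaches require $R$ to contain a field or to be unramified.

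Our main theorem establishes the conjecture for every such $R$, including the ramified rings of mixed characteristic. We deduce it from a statement about an arbitrary smooth projective $R$-scheme $X$: if a prime $\ell$ is invertible in $R$ and $X_K$ has a closed point of degree prime to $\ell$, then $X$ has a point over a finite \'etale $R$-algebra of degree prime to $\ell$. The proof rests on a moving theorem for local complete intersections over a noetherian local domain, which occupies the first part of the paper.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{CT}, Colliot-Th\'el\`ene asked how far the behaviour of a quadratic form over a regular local ring $R$ is governed by its behaviour over the fraction field $K$. Suppose that $2$ is invertible in $R$. A quadratic space over $R$ is a free module $V$ of finite rank with a quadratic form $q$ of unit discriminant. It is called isotropic if $q(v)=0$ for some unimodular vector $v\in V$. Colliot-Th\'el\`ene's conjecture asserts that $q$ is isotropic whenever $q_K$ is. When $\dim R\geq 2$, clearing the denominators of a zero of $q_K$ need not give a unimodular vector, and this is the whole difficulty. We refer to \cite{Ces} for the place of this conjecture among the problems on torsors over regular rings.

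The conjecture was proved by Panin \cite{Pa1} for rings containing ${\bf Q}$, and by Panin and Pimenov \cite{PP} for rings containing a field. Their strategy has two stages. A moving lemma first provides a point of the quadric $q=0$ over a finite \'etale cover of odd degree. A version of Springer's theorem over local rings, going back to Panin and Rehmann \cite{PR}, then removes the cover. Panin and his collaborators later carried these methods over to unramified rings of mixed characteristic; see \cite{Pa2} for the moving lemmas in that setting. All of them need $R$ to be a limit of smooth algebras over a field or over a discrete valuation ring. Recent work on the Grothendieck--Serre conjecture \cite{Liu} likewise concerns unramified rings. To our knowledge, apart from forms of small rank and rings of small dimension, the conjecture has remained open for general ramified rings, those in which the residue characteristic $p$ lies in the square of the maximal ideal. The local ring at the origin of $\ZZ[x_1,\dots,x_d]/(p-x_1\cdots x_d)$, with $d\geq2$, is a typical example. Our purpose is to prove the conjecture without restriction.

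The first part of the paper, Sections 2 and 3, does not involve quadratic forms, and its base ring need not be regular. In Section 2 we introduce \emph{virtual multisections} of a smooth projective scheme $X$ over a noetherian local domain. These are projective schemes $Y$ mapping to $X$ which have finite generic fibre and are local complete intersections of virtual relative dimension zero. The closed fibre of $Y$ may have large dimension. In Section 3 we show that, when the residue field is infinite, the degree of $Y$ is nevertheless an integral combination of degrees of finite \'etale schemes mapping to $X$. To do so we embed $Y$ in a smooth scheme of relative dimension $r$, blow it up, and cut the result by $r$ general hyperplanes. The exceptional divisor is a $\PP^{r-1}$-bundle over $Y$. Hence we gain $r-1$ dimensions and then lose $r$, and we arrive at a new virtual multisection with a smaller closed fibre. The base ring is never fibred over a smaller one, so its ramification plays no role.

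The second part begins with Section 4, where the base is regular. There Gabber's alterations supply virtual multisections, and we obtain the following result.

\begin{thm}\label{intro-index}
Let $R$ be a regular local ring with fraction field $K$, let $\ell$ be a prime number invertible in $R$, and let $X$ be a smooth projective $R$-scheme. If $X_K$ has a closed point of degree prime to $\ell$, then $X(S)\neq\emptyset$ for some finite \'etale $R$-algebra $S$ of degree prime to $\ell$.
\end{thm}

In Section 5 we apply this to a quadric, with $\ell=2$, and prove our main theorem.

\begin{thm}\label{intro-main}
Let $R$ be a regular local ring in which $2$ is invertible and let $K$ be its fraction field. A quadratic space over $R$ which is isotropic over $K$ is isotropic over $R$.
\end{thm}

Several comparison statements follow. The Witt index is the same over $R$ and over $K$, and so are the relations of representation between quadratic spaces (Corollary \ref{cor-subform}). For instance, a unit of $R$ which is a sum of $n$ squares in $K$ is a sum of $n$ squares in $R$. For parabolic subgroups of arbitrary reductive groups we obtain an analogue up to \'etale covers of degree prime to $\ell$ (Corollary \ref{cor-parabolic}). We do not settle the variants of the conjecture in which $2$ is not invertible or $R$ is only semilocal.

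The two-stage plan is that of \cite{Pa1}, and alterations of odd degree were brought into the subject in \cite{PP}. The replacement of a subscheme by its residual in a complete intersection is the classical operation of liaison \cite{PS}. Residual schemes and blow-ups are used in \cite{Hi} and \cite{KV} to smooth cycles over a field. Embedding a regular alteration in a projective space over a ramified ring is an idea from Gabber's proof of the non-negativity of intersection multiplicities (see \cite{Be}). Moving lemmas for the index over one-dimensional bases can be found in \cite{GLL}. Our contribution is the iterated construction of Section 3, which lowers the dimension of the closed fibre and keeps the complete intersection property. The background results on which we rely are stated in an appendix.

\tableofcontents

\section{Virtual multisections}

In Sections 2 and 3, $R$ is a noetherian local domain with fraction field $K$ and residue field $k$. An $R$-scheme is called projective if it admits a closed immersion into some $\PP^N_R$. The generic and closed fibres of an $R$-scheme $Y$ are written $Y_K$ and $Y_k$. We shall often use the fact that a non-empty closed subset of a projective $R$-scheme meets the closed fibre.

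\subsection{The \'etale index}

\begin{definition}
Let $X$ be an $R$-scheme. The \emph{\'etale index} $\ind(X/R)$ is the non-negative generator of the subgroup of $\ZZ$ spanned by the degrees of the finite \'etale $R$-schemes which admit an $R$-morphism to $X$.
\end{definition}

Thus a prime $\ell$ fails to divide $\ind(X/R)$ exactly when $X$ has a point over a finite \'etale $R$-algebra of degree prime to $\ell$.

\subsection{The definition of a virtual multisection}

We abbreviate ``local complete intersection'' to ``lci''. Morphisms of this kind and their virtual relative dimension are recalled in \ref{app-lci}.

\begin{definition}\label{def-virtual}
Let $X$ be an $R$-scheme. A \emph{virtual multisection} of $X$ is a projective $R$-scheme $Y$, possibly empty, together with an $R$-morphism $Y\rightarrow X$, such that:
\begin{itemize}
\item[i)] $Y\rightarrow\Spec(R)$ is lci of virtual relative dimension $0$;
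\item[ii)] $Y_K$ is finite over $K$.
\end{itemize}
Its \emph{degree} is $\deg Y=\dim_K H^0(Y_K,\OO_{Y_K})$.
\end{definition}

Condition i) implies that any closed immersion of $Y$ into a smooth $R$-scheme of pure relative dimension $r$ is regular of codimension $r$. We do not ask that $Y$ be flat over $R$. For example, the blow-up of the closed point of a regular local scheme of dimension $d\geq1$ satisfies i) and ii), and its closed fibre is $\PP^{d-1}_k$.

\begin{lem}\label{lem-regular}
Suppose that $R$ is regular. Let $Y$ be a regular integral projective $R$-scheme such that $Y_K$ is finite and non-empty. Then $Y\rightarrow\Spec(R)$ is lci of virtual relative dimension $0$.
\end{lem}

\begin{proof}
Choose a closed immersion $Y\subset\PP^N_R$. Both schemes are regular, so the immersion is regular. Its codimension is locally constant on $Y$, hence constant, and on the generic fibre it equals $N$.
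\end{proof}

\subsection{General hyperplanes}

Let $\Lambda\simeq R^{M+1}$ be the module of linear forms on $\PP^M_R$. We say that a property holds for a \emph{general} $f\in\Lambda$ if there is a non-empty Zariski open subset of the affine space $\Lambda\otimes k$ such that the property holds for each $f$ whose reduction lies in that subset. If $k$ is infinite, then finitely many such properties can be satisfied simultaneously. Although this notion only refers to the reduction of $f$, it gives control over points in every fibre.

\begin{lem}\label{lem-general}
Let $y$ be any point of $\PP^M_R$, and let $U\subset\PP^M_k$ be a smooth locally closed subscheme of pure dimension $n\geq1$. For a general $f\in\Lambda$:
\begin{itemize}
\item[i)] $f$ does not vanish at $y$;
\item[ii)] the zero scheme of $f$ on $U$ is empty or smooth of pure dimension $n-1$.
\end{itemize}
\end{lem}

\begin{proof}
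The forms vanishing at $y$ make up a submodule of $\Lambda$. It is a proper submodule, because some coordinate does not vanish at $y$. By Nakayama's lemma its image in $\Lambda\otimes k$ is a proper subspace, and i) holds whenever the reduction of $f$ lies outside this subspace. Assertion ii) is Bertini's theorem (\cite{Jo}, Part I, Section 6).
\end{proof}

\section{The moving theorem}

Throughout this section the residue field $k$ is assumed to be infinite.

\subsection{The residual scheme}

Let $P\subset\PP^b_R$ be a closed subscheme which is smooth over $R$ of pure relative dimension $r\geq1$. We write $\deg P$ for the degree of $P_K$ in $\PP^b_K$.

\begin{prop}\label{prop-residual}
Let $Y\subset P$ be a closed subscheme which is a virtual multisection of $P$, and let $\II$ be its ideal sheaf. Let $m\geq1$ be such that $\II(m-1)$ is generated by its global sections. Then there is a virtual multisection $Y'$ of $P$ with the following properties:
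\begin{itemize}
\item[i)] $\deg Y+\deg Y'=m^r\deg P$;
\item[ii)] if $\dim Y_k=e\geq1$, then $\dim Y'_k\leq e-1$;
\item[iii)] if $Y_k$ is finite or empty, then $Y'$ is finite \'etale over $R$.
\end{itemize}
\end{prop}

\begin{proof}
We first construct $Y'$ and then check its properties one at a time.

\bigskip
{\bf Step 1: The blow-up.}
\bigskip

Let $B\rightarrow P$ be the blow-up of $Y$ and let $E\subset B$ be the exceptional divisor. The immersion $Y\subset P$ is regular of codimension $r$. By Lemma \ref{lem-blowup}, the morphism $B\rightarrow P$ is lci of virtual relative dimension $0$, and $E=\PP(\II/\II^2)$ is a $\PP^{r-1}$-bundle over $Y$. Since $Y_K$ is finite and $B\setminus E=P\setminus Y$, we have
\begin{equation}\label{eq-dims}
\dim B_K\leq r,\qquad \dim E_K\leq r-1,\qquad \dim E_k\leq \dim Y_k+r-1 .
\end{equation}

Choose sections $s_0,\dots,s_a$ generating $\II(m-1)$, and let $x_0,\dots,x_b$ be the coordinates of $\PP^b_R$. The $s_j$ define a closed immersion $B\subset P\times_R\PP^a_R$. Composing with the Segre embedding, we get a closed immersion $B\subset\PP^M_R$ whose coordinates are the products $x_is_j$. A linear form $f$ on $\PP^M_R$ therefore determines a section $\widehat f$ of $\II(m)\subset\OO_P(m)$. The two are related as follows:
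\begin{itemize}
\item on $B\setminus E=P\setminus Y$, the sections $f$ and $\widehat f$ have the same zero scheme;
\item for $y\in Y$, the restriction of $f$ to the projective space $E_y$ is the linear form given by the class of $\widehat f$ in $\II(m)\otimes\kappa(y)$.
\end{itemize}

\bigskip
{\bf Step 2: The choice of the hyperplanes.}
\bigskip

We choose linear forms $f_1,\dots,f_r$ successively. Set $B_0=B$, let $B_j$ be the zero scheme of $f_j$ on $B_{j-1}$, and set $E_j=E\cap B_j$. We require that:
\begin{itemize}
\item[(a)] $f_j$ vanishes at no associated point of $B_{j-1}$;
\item[(b)] $f_j$ vanishes at no generic point of an irreducible component of $(B_{j-1})_K$, of $(E_{j-1})_K$ or of $(E_{j-1})_k$;
\item[(c)] $(B_j\setminus E)_k$ is empty or smooth over $k$ of pure dimension $r-j$.
\end{itemize}
Condition (c) holds for $j=0$, since $P$ is smooth. Conditions (a) and (b) concern finitely many points of $\PP^M_R$. Hence, once $f_1,\dots,f_{j-1}$ are chosen, Lemma \ref{lem-general} shows that a general $f_j$ satisfies all three conditions. We put $Y'=B_r$, with the morphism $Y'\subset B\rightarrow P$.

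By (a), the immersion $Y'\subset B$ is regular of codimension $r$. The three morphisms
$$Y'\longrightarrow B\longrightarrow P\longrightarrow\Spec(R)$$
are thus lci, of virtual relative dimensions $-r$, $0$ and $r$. Their composite is lci of virtual relative dimension $0$. By (b), each hyperplane lowers each of the three dimensions in (\ref{eq-dims}), so that
\begin{equation}\label{eq-after}
Y'_K\ \mbox{is finite},\qquad (E_r)_K=\emptyset,\qquad \dim (E_r)_k\leq\dim Y_k-1 .
\end{equation}
Here a scheme of negative dimension is empty. In particular $Y'$ is a virtual multisection of $P$.

\bigskip
{\bf Step 3: The degree.}
\bigskip

Let $Z\subset P_K$ be the common zero scheme of the sections $\widehat f_1,\dots,\widehat f_r$ of $\OO_P(m)$. Since $(E_r)_K$ is empty, we have $Z\setminus Y_K=Y'_K$. For the same reason, if $y\in Y_K$, then the forms $f_j$ have no common zero on $E_y$. The classes of the $\widehat f_j$ therefore span $\II(m)\otimes\kappa(y)$, and by Nakayama's lemma the $\widehat f_j$ generate $\II(m)$ near $y$. This proves the equality of schemes
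$$Z=Y_K\sqcup Y'_K .$$
Thus $Z$ is finite. It is cut out by $r$ sections of $\OO(m)$ on the smooth scheme $P_K$ of pure dimension $r$. By B\'ezout's theorem its degree is $m^r\deg P$, which proves i).

\bigskip
{\bf Step 4: The closed fibre.}
\bigskip

The fibre $Y'_k$ is the union of $(E_r)_k$ and of $(B_r\setminus E)_k$, and the latter is finite by (c). So ii) follows from (\ref{eq-after}).

Suppose now that $Y_k$ is finite or empty. Then $(E_r)_k$ is empty by (\ref{eq-after}), and hence so is the projective $R$-scheme $E_r$. Consequently $Y'$ is the subscheme of $P\setminus Y$ defined by the $r$ equations $\widehat f_j=0$. By (c), its closed fibre is \'etale over $k$. At each point $z\in Y'_k$ the differentials of local equations for the $\widehat f_j$ therefore form a basis of $\Omega^1_{P/R}\otimes\kappa(z)$. By the Jacobian criterion, $Y'$ is \'etale over $R$ at $z$. The locus where $Y'$ is not \'etale is closed and misses the closed fibre, so it is empty. Being \'etale and projective over $R$, the scheme $Y'$ is finite \'etale. This proves iii).
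\end{proof}

\subsection{The degree of a virtual multisection}

\begin{thm}\label{thm-moving}
Let $R$ be a noetherian local domain with infinite residue field, and let $X$ be a smooth projective $R$-scheme of pure relative dimension. Then $\ind(X/R)$ divides the degree of every virtual multisection of $X$.
\end{thm}

\begin{proof}
Let $Y\rightarrow X$ be a virtual multisection. We may suppose that $Y$ is not empty, and we argue by induction on $e=\dim Y_k\geq0$. Choose a closed immersion $Y\subset\PP^N_R$ with $N\geq1$. Together with the morphism to $X$, it gives a closed immersion of $Y$ into
$$P=X\times_R\PP^N_R .$$
This scheme is smooth and projective of pure relative dimension $r\geq1$. We fix a projective embedding of $P$.

Apply Proposition \ref{prop-residual} first to the empty subscheme of $P$, with $m=1$. We obtain a finite \'etale $R$-scheme of degree $\deg P$ which maps to $P$, and hence to $X$. So $\ind(X/R)$ divides $\deg P$.

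Next apply the proposition to $Y$, with $m$ large. We obtain a virtual multisection $Y'\rightarrow P\rightarrow X$ such that
$$\deg Y\equiv-\deg Y'\pmod{\ind(X/R)} .$$
If $e=0$, then $Y'$ is finite \'etale, and $\ind(X/R)$ divides $\deg Y'$ by definition. If $e\geq1$, then $\dim Y'_k\leq e-1$, and $\ind(X/R)$ divides $\deg Y'$ by the induction hypothesis. The theorem follows.
\end{proof}

\begin{rem}
The image of $Y'$ in $P$ need not be a local complete intersection. For this reason we keep $Y'$ inside the blow-up, and choose a new ambient scheme $P$ at each stage of the induction.
\end{rem}

\section{Smooth projective schemes over regular local rings}

We now prove Theorem \ref{intro-index}, in the following equivalent form.

\begin{thm}\label{thm-index}
Let $R$ be a regular local ring with fraction field $K$, let $\ell$ be a prime number invertible in $R$, and let $X$ be a smooth projective $R$-scheme. Suppose that $X_K$ has a closed point $x$ whose degree $n$ is prime to $\ell$. Then $\ind(X/R)$ is prime to $\ell$.
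\end{thm}

\begin{proof}
We reduce to rings for which alterations are available, and then apply Theorem \ref{thm-moving}.

\bigskip
{\bf Step 1: Reduction to rings essentially of finite type over $\ZZ$.}
\bigskip

By Theorem \ref{thm-popescu}, $R$ is a filtered colimit of regular local rings $R_\alpha$ essentially of finite type over $\ZZ$. We localize each $R_\alpha$ at the inverse image of the maximal ideal of $R$. This does not change the colimit, and it makes the maps $R_\alpha\rightarrow R$ local. In particular $\ell$ is invertible in $R_\alpha$. These maps need not be injective. If $\mathfrak p_\alpha$ is the kernel, then $K$ is the colimit of the local rings $O_\alpha=(R_\alpha)_{\mathfrak p_\alpha}$.

By the usual limit arguments (\cite{EGA}, IV, Sections 8 and 17.7), for some $\alpha$ the following data exist:
\begin{itemize}
\item a smooth projective $R_\alpha$-scheme $X_\alpha$ with $X_\alpha\otimes R\simeq X$;
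\item an $O_\alpha$-algebra $C$, free of rank $n$, with $C\otimes K\simeq\kappa(x)$;
\item an $R_\alpha$-morphism $\Spec(C)\rightarrow X_\alpha$.
\end{itemize}
Let $K_\alpha$ be the fraction field of $R_\alpha$. The $K_\alpha$-algebra $C\otimes_{O_\alpha}K_\alpha$ has dimension $n$, so one of its residue fields has degree prime to $\ell$. Hence the generic fibre of $X_\alpha$ has a closed point of degree prime to $\ell$. By base change, $\ind(X/R)$ divides $\ind(X_\alpha/R_\alpha)$. We may therefore assume that $R$ is essentially of finite type over $\ZZ$.

We also replace $X$ by its connected component containing $x$. Then $X$ has pure relative dimension.

\bigskip
{\bf Step 2: A virtual multisection of degree prime to $\ell$.}
\bigskip

Let $Z$ be the closure of $x$ in $X$, with its reduced structure, and choose a closed immersion $Z\subset\PP^N_R$. Write $R$ as a localization of a finitely generated $\ZZ[1/\ell]$-subalgebra $A$. The closure $Z_A$ of $Z$ in $\PP^N_A$ is integral, and $Z_A\otimes_AR=Z$. Theorem \ref{thm-gabber} provides a regular integral scheme $Y_A$ and a projective surjective morphism $Y_A\rightarrow Z_A$ which is generically finite of some degree $n'$ prime to $\ell$.

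The scheme $Y=Y_A\otimes_AR$ is regular, integral and projective over $R$, and it maps to $X$. Its generic fibre is the spectrum of a field of degree $nn'$ over $K$. By Lemma \ref{lem-regular}, $Y$ is a virtual multisection of $X$, and its degree $nn'$ is prime to $\ell$. If the residue field of $R$ is infinite, Theorem \ref{thm-moving} completes the proof.

\bigskip
{\bf Step 3: Finite residue fields.}
\bigskip

Suppose that the residue field is finite, and choose a prime $\lambda\neq\ell$. Put $R_0=R$ and $R_{j+1}=R_j[t]/(g_j)$, where $g_j$ is monic of degree $\lambda$ with irreducible reduction. Each $R_j$ is a regular local ring, finite \'etale of degree $\lambda^j$ over $R$. Their union $R_\infty$ is a local domain with infinite residue field. It is flat over $R$, and it is noetherian by \cite{EGA}, $0_{\rm III}$, 10.3.1.3.

By flat base change, $Y\otimes R_\infty$ is a virtual multisection of $X\otimes R_\infty$ of degree $nn'$. By Theorem \ref{thm-moving}, there is a finite \'etale $R_\infty$-scheme $T$ of degree prime to $\ell$ with an $R$-morphism to $X$. For $j$ large, $T$ and this morphism come from a finite \'etale $R_j$-scheme $T_j$ mapping to $X$. Over $R$, the scheme $T_j$ is finite \'etale of degree $\lambda^j\deg T$, which is prime to $\ell$.
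\end{proof}

\section{The main theorem and its consequences}

\subsection{Colliot-Th\'el\`ene's conjecture}

\begin{proof}[Proof of Theorem \ref{intro-main}]
Let $(V,q)$ be a quadratic space over $R$ such that $q_K$ is isotropic. Its rank is then at least $2$. Let $Q$ be the quadric $q=0$ in the projective space of lines in $V$. Since $2$ and the discriminant of $q$ are units, $Q$ is smooth and projective over $R$. By hypothesis $Q$ has a $K$-point.

Theorem \ref{thm-index}, with $\ell=2$, gives a finite \'etale $R$-algebra $S$ of odd degree and a point of $Q(S)$. This point is a direct summand of rank one of $V\otimes_RS$ on which $q$ vanishes. As $S$ is semilocal, the summand is free, and a generator is a unimodular zero of $q_S$. Theorem \ref{thm-springer} now shows that $q$ is isotropic over $R$.
\end{proof}

\subsection{Witt indices and representations}

Let ${\bf H}$ denote the hyperbolic plane.

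\begin{cor}\label{cor-subform}
Let $R$ be a regular local ring in which $2$ is invertible, with fraction field $K$. Let $q$ and $q'$ be quadratic spaces over $R$.
\begin{itemize}
\item[i)] If $q_K$ has Witt index $i$, then $q\simeq{\bf H}^i\perp q_0$ for a quadratic space $q_0$ which is anisotropic over $K$.
\item[ii)] If $q'_K$ is isometric to a subspace of $q_K$, then $q'$ is isometric to an orthogonal summand of $q$.
\item[iii)] A unit of $R$ which is represented by $q$ over $K$ is represented by $q$ over $R$.
\end{itemize}
\end{cor}

\begin{proof}
A unimodular isotropic vector lies in a hyperbolic plane, which splits off as an orthogonal summand. So i) follows from Theorem \ref{intro-main} by induction on $i$.

For ii), let $n$ be the rank of $q'$. The space $q\perp-q'$ has Witt index at least $n$ over $K$. By i), there is a space $q''$ over $R$ such that
$$q\perp-q'\simeq{\bf H}^n\perp q''\simeq q'\perp q''\perp-q' .$$
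Witt cancellation holds over local rings in which $2$ is invertible (\cite{Sch}, Chapter 1, Section 6). Hence $q\simeq q'\perp q''$. Assertion iii) is the case of ii) in which $q'$ has rank one.
\end{proof}

\subsection{Parabolic subgroups}

Colliot-Th\'el\`ene and Panin have conjectured an analogue of Theorem \ref{intro-main} for parabolic subgroups of reductive groups (see \cite{Ces}). Theorem \ref{thm-index} gives it up to an \'etale cover.

\begin{cor}\label{cor-parabolic}
Let $G$ be a reductive group scheme over a regular local ring $R$ with fraction field $K$, and let $\ell$ be a prime invertible in $R$. If $G_K$ has a parabolic subgroup of a given type, then so does $G_S$ for some finite \'etale $R$-algebra $S$ of degree prime to $\ell$.
\end{cor}

\begin{proof}
The scheme of types of parabolic subgroups is finite \'etale over $R$. Since $R$ is normal, the given type extends uniquely from $K$ to $R$. The parabolic subgroups of this type are parametrized by a smooth projective $R$-scheme (\cite{SGA3}, XXVI, Section 3). This scheme has a $K$-point, and Theorem \ref{thm-index} applies to it.
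\end{proof}

\section{Appendix}

\subsection{Local complete intersection morphisms}\label{app-lci}

All schemes in this subsection are noetherian. A closed immersion is \emph{regular of codimension $c$} if, near each point of the subscheme, its ideal is generated by a regular sequence of length $c$. A morphism of finite type is \emph{lci of virtual relative dimension $\delta$} if, locally on its source, it is a regular immersion of some codimension $c$ followed by a smooth morphism of relative dimension $c+\delta$. We use the following standard facts (\cite{SGA6}, VIII, Section 1; \cite{EGA}, IV, 19.1).
\begin{itemize}
\item If $Y\rightarrow S$ is lci of virtual relative dimension $\delta$, then any closed $S$-immersion of $Y$ into a smooth $S$-scheme of pure relative dimension $r$ is regular of codimension $r-\delta$.
\item A composite of lci morphisms is lci, and the virtual relative dimensions add. Flat base change preserves lci morphisms and their virtual relative dimensions.
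\item A closed immersion between regular schemes is regular.
\end{itemize}

The next lemma is also well known. We include the proof because the induction in Theorem \ref{thm-moving} depends on it.

\begin{lem}\label{lem-blowup}
Let $Y\subset P$ be a regular immersion of codimension $r\geq1$ with ideal $\II$. Then the blow-up $B\rightarrow P$ of $Y$ is lci of virtual relative dimension $0$, and its exceptional divisor is the $\PP^{r-1}$-bundle $\PP(\II/\II^2)$ over $Y$.
\end{lem}

\begin{proof}
The sheaf $\II/\II^2$ is locally free of rank $r$ on $Y$, and its symmetric algebra is $\bigoplus_n\II^n/\II^{n+1}$. This gives the second assertion.

For the first, we may suppose that $P=\Spec(A)$ and that $\II$ is generated by a regular sequence $a_1,\dots,a_r$. Regular sequences in a noetherian local ring may be permuted, so it is enough to treat the chart $A[\II/a_1]$. Put $b_i=a_1t_i-a_i$ for $2\leq i\leq r$, and
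$$C=A[t_2,\dots,t_r]/(b_2,\dots,b_r).$$
Let $\mathfrak p$ be a prime of $A[t_2,\dots,t_r]$ containing the $b_i$. If $a_1\notin\mathfrak p$, then up to units the $b_i$ are translates of the variables, and they form a regular sequence at $\mathfrak p$. If $a_1\in\mathfrak p$, then $a_1,b_2,\dots,b_r$ is a regular sequence at $\mathfrak p$, because $b_i\equiv-a_i$ modulo $a_1$. Hence so is $b_2,\dots,b_r,a_1$.

It follows that $\Spec(C)$ is regularly immersed of codimension $r-1$ in ${\bf A}^{r-1}_A$, and that $a_1$ is not a zero divisor in $C$. Thus $C$ embeds in $C[1/a_1]=A[1/a_1]$, with image $A[\II/a_1]$. The lemma follows.
\end{proof}

\subsection{Alterations, approximation and odd degree descent}

The first result is due to Gabber. It follows from \cite{IT}, Theorem 2.1 when $Z$ has positive characteristic, and from \cite{IT}, Theorem 2.4 when $Z$ is flat over $\ZZ[1/\ell]$; see also \cite{Te}.

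\begin{thm}\label{thm-gabber}
Let $\ell$ be a prime and let $Z$ be an integral separated scheme of finite type over $\ZZ[1/\ell]$. There exist a regular integral scheme $Z'$ and a projective surjective morphism $Z'\rightarrow Z$ which is generically finite of degree prime to $\ell$.
\end{thm}

The second is the main theorem of Popescu's paper \cite{Po}. It includes the ramified case.

\begin{thm}\label{thm-popescu}
Every regular local ring is a filtered colimit of regular local rings essentially of finite type over $\ZZ$.
\end{thm}

The third is Springer's theorem over local rings, developed in \cite{PR} and \cite{PP}. The statement below is a special case of the main theorem of Gille and Neher \cite{GN}.

\begin{thm}\label{thm-springer}
Let $R$ be a local ring in which $2$ is invertible, let $q$ be a quadratic space over $R$, and let $S$ be a finite \'etale $R$-algebra of odd degree. If $q_S$ has a unimodular zero, then so does $q$.
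\end{thm}

\end{document}
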